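\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\bA}{\mathbf A}
\newcommand{\bV}{\mathbf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}

\begin{document}

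\title{Uniqueness and stability of Sadovskii vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p\le\infty$, Abe, Choi, Jeong, Sim and Woo obtained touching dipoles of the planar Euler equations by maximizing the energy under impulse and $L^p$ constraints, and proved that the set of maximizers is stable. We show that the maximizer is unique up to translation for every $p$. In fact, up to translation and scaling, it is the only compactly supported solution of its Euler--Lagrange equation. Each of these vortices is therefore orbitally stable by itself.

The result is a special case of a theorem on general vorticity functions. If $f=F'$ is nondecreasing and $F/f$ is convex, then a traveling dipole, touching or not, is determined by the maximum of its stream function. This gives individually stable dipoles of every speed for each strictly increasing $f$ in this class, including infinitely differentiable Sadovskii vortices. The proof uses the pressure and the flow angle as coordinates. In these coordinates a dipole solves a convex fully nonlinear elliptic equation on a rectangle.
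\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sadovskii Vortices}

A planar Euler flow with vorticity odd in $x_2$ is described on $\R^2_+=\{x_2>0\}$ by
\begin{equation}\label{euler}
\partial_t\zeta+\nabla^\perp\cG[\zeta]\cdot\nabla\zeta=0,\qquad
\cG[\zeta](\bx)=\int_{\R^2_+}G(\bx,\by)\zeta(\by)\,\dd\by,
\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$ and $G(\bx,\by)=\frac1{4\pi}\log(1+4x_2y_2|\bx-\by|^{-2})$. We consider bounded initial data with bounded support. The solution is then global and unique, it is transported by an area-preserving flow, and it conserves the energy and the impulse
\[
E(\zeta)=\frac12\int_{\R^2_+}\zeta\,\cG[\zeta]\,\dd\bx,\qquad I(\zeta)=\int_{\R^2_+}x_2\zeta\,\dd\bx .
\]

\begin{definition}
A \emph{vorticity function} is a nondecreasing, left-continuous function $f:\R\to[0,\infty)$ that vanishes on $(-\infty,0]$. We write $F(t)=\int_0^tf$. A \emph{dipole} for $f$ with speed $W>0$ is a nonzero $\omega\in L^\infty(\R^2_+)$ with bounded support such that
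\begin{equation}\label{dipole}
\omega=f(\Psi),\qquad \Psi:=\cG[\omega]-Wx_2 .
\end{equation}
Its \emph{amplitude} is $M=\max\Psi$.
\end{definition}

A dipole gives the traveling wave $\omega(\bx-Wt\be_1)$. Following \cite{ACJSW}, we call it a \emph{Sadovskii vortex} if the support of its odd extension contains a disc centered on the $x_1$-axis. The model vorticity functions are
\[
f_p(t)=t_+^{1/(p-1)}\quad(1<p<\infty),\qquad f_\infty=\one_{(0,\infty)} .
\]
The case $p=2$ gives the Chaplygin--Lamb dipole. The case $p=\infty$ gives the Sadovskii patch, constructed by Choi--Jeong--Sim \cite{CJS} and by Huang--Tong \cite{HT}.

Let $\cS(p)$ be the set of maximizers of $E$ among $\omega\ge0$ with $I(\omega)\le1$ and $\|\omega\|_p\le1$. Abe, Choi, Jeong, Sim and Woo \cite[Theorem 1.2 and Sections 2--4]{ACJSW} proved that $\cS(p)\ne\emptyset$ for $1<p\le\infty$. They showed that each maximizer is a bounded, compactly supported Sadovskii vortex, saturates both constraints, and solves
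\begin{equation}\label{EL}
\omega=\kappa f_p(\cG[\omega]-Wx_2)\qquad\text{for some }\kappa,W>0 .
\end{equation}
They also proved that the \emph{set} $\cS(p)$ is orbitally stable. This allows a perturbed solution to drift between different maximizers. Uniqueness for $p=2$ is due to Burton \cite{Bu}. For $p\neq2$ it is posed as an open problem in \cite{ACJSW}, and again by Qin--Sim--Woo \cite[Section 1.5]{QSW}.

\subsection{Main Results}

We call a dipole $\omega$ \emph{orbitally stable} if the following holds for every $r\in(1,\infty)$ and for each of the two norms
\[
\|\cdot\|=\|\cdot\|_r+\|x_2(\cdot)\|_1,\qquad \|\cdot\|=\|\cdot\|_1+\|\cdot\|_r+\|x_2(\cdot)\|_1 .
\]
For every $\varepsilon>0$ there is $\delta>0$ such that, if $\zeta_0\geq0$ is bounded with bounded support and $\|\zeta_0-\omega\|<\delta$, then the solution of \eqref{euler} satisfies
\[
\inf_{c\in\R}\|\zeta(t)-\omega(\cdot-c\be_1)\|<\varepsilon\qquad\text{for all }t\in\R .
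\]

\begin{theorem}[Classification of the Sadovskii family]\label{thm:power}
For each $p\in(1,\infty]$ there is a Sadovskii vortex $\omega_p$ with the following properties.
\begin{itemize}
\item[(i)] \textbf{Classification.} Every nonzero bounded solution of \eqref{EL} with bounded support equals $\varepsilon\,\omega_p(\rho(\bx-c\be_1))$ for some $\varepsilon,\rho>0$ and $c\in\R$.
\item[(ii)] \textbf{Uniqueness of the maximizer.} $\cS(p)=\{\omega_p(\cdot-c\be_1):c\in\R\}$.
\item[(iii)] \textbf{Stability.} The vortex $\omega_p$ is orbitally stable.
\end{itemize}
\end{theorem}

Part (i) assumes no variational property and no symmetry in $x_1$. In (iii) the exponent $r$ is unrelated to $p$, and the restriction to maximizers of minimal mass, made in \cite{ACJSW} for stability in $L^1$, disappears.

\begin{remark}
If $\Omega\subset\R^2_+$ is bounded and open and $\cG[\one_\Omega]=Wx_2$ on $\partial\Omega$ with $W>0$, then $\one_\Omega$ solves \eqref{EL} with $p=\infty$, by the maximum principle. Hence the patches of \cite{CJS}, \cite{HT} and \cite{ACJSW} agree up to translation and scaling.
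\end{remark}

The proof does not need $f$ to be a power.

\begin{definition}
A vorticity function $f\not\equiv0$ is \emph{admissible} if $F/f$ is convex on the interval $\{f>0\}=(\gamma,\infty)$. The number $\gamma\ge0$ is the flux constant.
\end{definition}

An admissible $f$ is continuous except possibly at $\gamma$. Examples are $f_p(t-\gamma)$, $\min\{t_+,1\}$, and the $C^\infty$ function
\begin{equation}\label{flat}
f(t)=(1+1/t)\,e^{-1/t}\quad(t>0),\qquad\text{for which}\quad f'=t^{-3}e^{-1/t},\quad F/f=t^2/(1+t).
\end{equation}

\begin{theorem}[Uniqueness for general vorticity functions]\label{thm:unique}
Let $f$ be admissible. Two dipoles for $f$ with the same amplitude have the same speed and are horizontal translates of each other.
\end{theorem}

\begin{theorem}[Stable dipoles and smooth Sadovskii vortices]\label{thm:stable}
Let $f$ be admissible and strictly increasing on $(\gamma,\infty)$, or let $f=f_\infty$. For every $W>0$ there is an orbitally stable dipole for $f$ with speed $W$. If $\gamma=0$, it is a Sadovskii vortex. If $f$ is given by \eqref{flat}, its odd extension belongs to $C_c^\infty(\R^2)$.
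\end{theorem}

Along the way we show that, for an arbitrary vorticity function, $\Psi$ has exactly one critical point in $\R^2_+$ (Proposition~\ref{prop:center}). For maximizers with $2<p<\infty$, uniqueness of the maximum point was proved in \cite[Theorem 1.6]{QSW}.

\subsection{Key Ideas}

\noindent\textbf{Pressure and angle as coordinates.}
Let $P=\frac12|\nabla\Psi|^2+F(\Psi)$, which is minus the pressure, and let $\theta$ be the direction of $\nabla\Psi$. The map $(P,\theta)$ sends a quadrant diffeomorphically onto $(0,F(M))\times(0,\pi)$. Two dipoles of equal amplitude thus live on the same rectangle, whatever their free boundaries are. The momentum balance provides a potential $H(P,\theta)$ with
\[
H_{PP}+N(P,H+H_{\theta\theta})=0,
\]
where $N$ depends only on $f$ and is increasing and convex in its second argument. No derivative of $f$ appears, so patches and smooth vortices are treated together.

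\medskip
\noindent\textbf{Comparison modulo $\cos\theta$.}
The equation is unchanged if we add to $H$ an affine function of $P$ times $\cos\theta$ or $\sin\theta$. We therefore compare two potentials on each slice $\{P=\text{const}\}$ only up to a multiple of $\cos\theta$, as one compares support functions of convex sets up to translation. A maximum principle shows that two distinct potentials are ordered in this sense on some slice. A sliding argument shows that they are ordered on no such slice. Admissibility enters this argument only once, to make rescaled potentials into supersolutions.

\subsection{Related Topics}

\noindent\textbf{Traveling dipoles.}
Existence for general vorticity functions goes back to Norbury \cite{No}. Stability of sets of maximizers was proved in \cite{BNL}, and stability of the Chaplygin--Lamb dipole in \cite{AC}. Uniqueness is studied for concentrated pairs in \cite{CQZZ}, and along a family issuing from the Chaplygin--Lamb dipole in \cite{AJQZ}. The geometry of variational Sadovskii vortices is described in \cite{QSW,HT2}, and del Pino--Musso--Wei \cite{DMW} proved nondegeneracy of a Sadovskii patch. The existence of a $C^\infty$ touching dipole is another question of \cite{ACJSW}. Chen--Zhang \cite{CZ} constructed a smooth, orbitally stable dipole by perturbing the Chaplygin--Lamb dipole; Theorem~\ref{thm:stable} is not perturbative.

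\medskip
\noindent\textbf{Semilinear equations.}
In planar domains that are symmetric and convex in two orthogonal directions, positive solutions are determined by their maximum \cite{HK,DGP}. A dipole in the half-plane has only one such symmetry. Uniqueness for the Lane--Emden equation in convex planar domains was recently proved in \cite{BCDT,CLPZZ}. Those proofs also use the normal angle and support functions, and they rest on the power convexity of ground states. We need no convexity of streamlines. Convexity of $F/f$ appears as a hypothesis in the concavity theorem of Borrelli--Mosconi--Squassina \cite{BMS}.

\medskip
\noindent\textbf{Hodograph and sliding methods.}
The first-order system for the pressure and the flow angle is classical; see \cite{GXX} for rigidity results based on the angle. Martin \cite{Ma} used the pressure and the stream function as independent variables, and our potential is a Legendre-type variant of his idea. The sliding method is that of Berestycki--Nirenberg \cite{BN}.

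\subsection{Open Problems}

For admissible $f$ other than the powers $f_p$, we do not prove that every amplitude $M>\gamma$ occurs, that the speed determines the dipole, or that every dipole is stable. We do not know whether Theorem~\ref{thm:unique} holds for all vorticity functions.

\subsection{Organization of the Paper}

Sections~\ref{sec:structure} and~\ref{sec:potential} describe dipoles for an arbitrary vorticity function and construct the potential. Section~\ref{sec:comparison} contains the sliding argument, and Section~\ref{sec:ground} a variational construction for admissible $f$. The theorems are proved in Section~\ref{sec:proofs}.

\section{Structure of Dipoles}\label{sec:structure}

In this section and the next, $\omega$ is a dipole for an arbitrary vorticity function. Subscripts on $\Psi$ denote derivatives, and $\cQ=\{x_1>0,\ x_2>0\}$. We have $\Psi\in W^{2,r}_{\rm loc}(\overline{\R^2_+})$ for all $r<\infty$, and
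\begin{equation}\label{decay}
D^k(\Psi+Wx_2)=O(|\bx|^{-1-k})\qquad\text{as }|\bx|\to\infty .
\end{equation}
Set $q=|\nabla\Psi|$ and $P=\frac12q^2+F(\Psi)$. Since $-\Delta\Psi=f(\Psi)$, almost everywhere
\begin{equation}\label{gradP}
(\partial_2P,-\partial_1P)=\Psi_1\nabla\Psi_2-\Psi_2\nabla\Psi_1 .
\end{equation}

\subsection{Symmetry}

The following argument is an infinitesimal form of continuous Steiner symmetrization, cf.\ \cite{Br,CHVY}.

\begin{lemma}\label{lem:sym}
After a horizontal translation, $\Psi$ is even in $x_1$, and for each $R>0$ there is $c_R>0$ with
\begin{equation}\label{hopf}
-\Psi_1\ge c_R\,x_1x_2\qquad\text{in }\cQ\cap B_R .
\end{equation}
In particular $\Psi_2(x_1,0)$ is strictly decreasing for $x_1\ge0$.
\end{lemma}

\begin{proof}
For $0<t<\|\omega\|_\infty$, the set $\{\omega>t\}$ is a bounded open superlevel set of $\Psi$. Hence $\Psi_1$ has zero integral over each maximal horizontal segment in it. For $(\bx,t)$ in $\Sigma=\{0<t<\omega(\bx)\}$, let $c(\bx,t)$ be the abscissa of the midpoint of the segment through $\bx$. The kernel $\partial_{x_1}G$ is antisymmetric and locally integrable, so
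\[
0=\int_\Sigma c\,\Psi_1=\frac12\iint_{\Sigma\times\Sigma}\big(c(\bx,t)-c(\by,t')\big)\,\partial_{x_1}G(\bx,\by).
\]
Fix $t,t'$, heights $x_2\ne y_2$, and two segments with midpoints $c,c'$. The integral over this pair of segments is $(c-c')\Gamma'(c-c')$, where $\Gamma$ is the convolution of $G$, as a function of $x_1-y_1$, with the indicators of two centered intervals. Since $G$ is strictly decreasing in $|x_1-y_1|$, we have $z\Gamma'(z)<0$ for $z\ne0$. Thus $c$ is a.e.\ constant, and we may assume $c=0$.

Now $\omega$ is even and nonincreasing in $|x_1|$. So $-\Psi_1\not\equiv0$ is superharmonic in $\cQ$ and vanishes on $\partial\cQ$ and at infinity. It is therefore positive. Hopf's lemma gives \eqref{hopf} on $\cQ\cap\partial B_R$, and comparison with the harmonic function $x_1x_2$ gives it inside. For the last claim, integrate \eqref{hopf} in $x_1$, divide by $x_2$, and let $x_2\to0$.
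\end{proof}

From now on dipoles are centered in this way. Let $T=\max\{x_2:\Psi(0,x_2)\ge0\}>0$.

\begin{lemma}\label{lem:top}
We have $\Psi_2(0,0)\ge-\Psi_2(0,T)>0$. Hence $\Psi_2(\cdot,0)$ has exactly one positive zero $a$.
\end{lemma}

\begin{proof}
We use moving planes. For $h\ge T/2$ let $v_h(\bx)=\Psi(\bx)-\Psi(x_1,2h-x_2)$ on the strip $0\le x_2\le h$. Fix $R$ with $\Psi_2<0$ outside $B_R$. Then $v_h>0$ for $|\bx|\ge R$ and $x_2<h$, and $v_h\ge0$ on the whole strip when $h$ is large.

Suppose $v_h\ge0$. Since $f$ is nondecreasing, $v_h$ is superharmonic. So $v_h>0$ in the open strip, and $\Psi_2<0$ on $\{x_2=h\}$ by Hopf's lemma. If $h>T/2$, then also $v_h=-\Psi(x_1,2h)>0$ on $\{x_2=0\}$. In that case $v_h/(h-x_2)$, which is continuous in $(\bx,h)$, has a positive minimum on $\{|\bx|\le R,\ 0\le x_2\le h\}$. Thus $v_{h'}\ge0$ for $h'$ near $h$.

It follows that $v_h\ge0$ for all $h\ge T/2$, and that $\Psi_2(0,T)<0$. Since $v_{T/2}(0,0)=0$, we get $0\le\partial_2v_{T/2}(0,0)=\Psi_2(0,0)+\Psi_2(0,T)$. Finally, $\Psi_2(x_1,0)$ decreases strictly to $-W$.
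\end{proof}

\subsection{Uniqueness of the Vortex Center}

We study nodal domains of a derivative of $\Psi$, in the spirit of \cite{CC}, using rotations in place of translations.

\begin{proposition}\label{prop:center}
The function $\Psi$ has exactly one critical point $\bz=(0,z)$ in $\R^2_+$.
\end{proposition}

\begin{proof}
A maximum point exists, and all critical points lie on the $x_2$-axis by \eqref{hopf}. Suppose that $(0,z)$ and $(0,z')$ are critical, and let $z<b<z'$. In $\cQ$ set
\[
\chi=x_1\Psi_2-(x_2-b)\Psi_1,\qquad \rho=\frac{\chi}{-\Psi_1}=x_2-b-\frac{x_1\Psi_2}{\Psi_1}.
\]
By \eqref{gradP}, $\Psi_1^2\nabla\rho=(-\Psi_1\Psi_2-x_1\partial_2P,\ \Psi_1^2+x_1\partial_1P)$. Using \eqref{gradP} again, we find $\operatorname{div}(\Psi_1^2\nabla\rho)=0$ weakly in $\cQ$.

We claim that every bounded component $D$ of $\{\chi\ne0\}\cap\cQ$ has a boundary point on $\partial\cQ$ at which $\chi\ne0$. Otherwise $\chi\one_D\in H^1_0(\cQ)$. Let $\eta$ be a cutoff equal to $0$ within distance $\varepsilon$ of $\partial\cQ$ and to $1$ beyond distance $2\varepsilon$, with $|\nabla\eta|\le1/\varepsilon$. Testing with $\eta^2\rho\one_D$ gives
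\[
\int_D\eta^2\Psi_1^2|\nabla\rho|^2\le4\int_D\chi^2|\nabla\eta|^2 .
\]
The right side tends to $0$ with $\varepsilon$ by Hardy's inequality. So $\rho$ is constant on $D$. This is impossible because $\rho=0$ on $\partial D\cap\cQ$.

By \eqref{hopf}, $\rho\to z-b<0$ at $(0,z)$ and $\rho\to z'-b>0$ at $(0,z')$. Let $D\subset\{\chi<0\}$ and $D'\subset\{\chi>0\}$ be the components that contain small half-discs about these points. From \eqref{decay} and $\Psi_1(0,x_2)=0$ we get $\chi/x_1\to-W$ at infinity, so $D'$ is bounded. On $\partial\cQ$, the function $\chi$ is positive exactly on $(0,a)\times\{0\}$ and negative exactly on $(a,\infty)\times\{0\}$. By the claim, a simple arc in $D'$ joins $(0,z')$ to a point $(a',0)$ with $0<a'<a$. This arc cuts off a bounded part of $\cQ$ containing $D$. Then $\chi=0$ on $\partial D\cap\partial\cQ$, contrary to the claim.
\end{proof}

\section{The Pressure--Angle Potential}\label{sec:potential}

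We now transfer the dipole to a rectangle and derive the equation that it satisfies there.

\subsection{The Change of Variables}

Let
\[
\bn=(-\sin\theta,\cos\theta),\qquad \bt=\partial_\theta\bn=(-\cos\theta,-\sin\theta).
\]
Since $\Psi_1<0$ in $\cQ$, the relation $\nabla\Psi=q\bn$ defines $\theta\in(0,\pi)$ there. Put
\[
P_W=\tfrac12W^2,\quad P_T=P(0,T),\quad P_C=P(0,0),\quad P_M=F(M),\qquad \cR=(0,P_M)\times(0,\pi).
\]

\begin{lemma}\label{lem:hodo}
The map $\bx\mapsto(P,\theta)$ is a $C^1$ diffeomorphism of $\cQ$ onto $\cR$. Its inverse extends continuously to a map $\overline\cR\to\overline\cQ\cup\{\infty\}$, which equals $(a,0)$ for $P=0$ and $\bz$ for $P=P_M$. As $P$ increases:
\begin{itemize}
\item on $\theta=0$, the point $\bx$ moves along the $x_1$-axis to the origin, reached at $P_C$, and then up the $x_2$-axis to $\bz$;
\item on $\theta=\pi$, it moves along the $x_1$-axis to $\infty$, reached at $P_W$, and then down the $x_2$-axis to $\bz$.
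\end{itemize}
Moreover $0<P_W<P_T\le P_C<P_M$.
\end{lemma}

\begin{proof}
Where $q\ne0$, \eqref{gradP} reads $(\partial_2P,-\partial_1P)=q^2\nabla\theta$. Thus $\operatorname{div}(q^2\nabla\theta)=0$ with a H\"older continuous coefficient. By Schauder theory, $P$ and local branches of $\theta$ are $C^1$ in $\R^2_+\setminus\{\bz\}$. On the $x_2$-axis we have $\theta=0$ below $\bz$ and $\theta=\pi$ above $\bz$. There \eqref{hopf} shows that $\partial_2P=q^2\partial_1\theta$ is positive below $\bz$ and negative above. On the $x_1$-axis, $P=\frac12\Psi_2^2$. Hence $P$ increases strictly from $0$ to $P_M$ along each of the two paths in the statement, and $\theta$ equals $0$ on the first and $\pi$ on the second. The last assertion follows from this and Lemma~\ref{lem:top}.

In complex notation, $\Lambda=\theta+iP$ satisfies $\bar\partial\Lambda=k\,\overline{\partial\Lambda}$ with $k=(1-q^2)/(1+q^2)$. So $\Lambda$ is locally quasiregular in $\cQ$. It is therefore open and discrete, with positive local degrees \cite[Chapter 5]{AIM}. Remove from $\cQ\cap B_{1/\varepsilon}$ the discs of radius $\varepsilon$ about $\bz$ and $(a,0)$. The boundary of the remaining domain consists of four consecutive arcs on which, uniformly as $\varepsilon\to0$,
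\[
\theta=0,\qquad P\to P_M,\qquad\theta\to\pi,\qquad P\to0 .
\]
Fix a point with $0<\theta<\pi$. For small $\varepsilon$, the image of the boundary winds once around it if $0<P<P_M$, and does not wind around it if $P>P_M$. The point has exactly one preimage in the first case and none in the second. By openness the value $P=P_M$ is not attained. So the map is a locally quasiconformal homeomorphism onto $\cR$.

Its inverse solves the Beltrami equation with the locally H\"older continuous coefficient $-k\circ\Lambda^{-1}$. A homeomorphic solution of such an equation is a $C^1$ diffeomorphism \cite[Chapter 15]{AIM}. The continuous extension follows from the boundary behavior above and the compactness of $\overline\cQ\cup\{\infty\}$.
\end{proof}

\subsection{The Potential and Its Equation}

For $F(t)\le P$ define
\[
s(P,t)=\int_0^t\sqrt{2(P-F(\tau))}\,\dd\tau,\qquad S(P)=\int_0^\infty\sqrt{2(P-F(\tau))_+}\,\dd\tau .
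\]
For $P>0$, the map $t\mapsto s(P,t)$ is an increasing bijection of $\{F<P\}$ onto $(-\infty,S(P))$. Define $N(P,\sigma)$ for $\sigma<S(P)$ by $N(P,s(P,t))=-s_{PP}(P,t)$. Then
\begin{equation}\label{N}
N(P,0)=0,\qquad N_\sigma(P,s(P,t))=\big(2(P-F(t))\big)^{-2}.
\end{equation}
In particular $N$ is increasing and convex in $\sigma$.

By \eqref{gradP}, the vector-valued form $P\,\dd\bx-\nabla\Psi\,\dd\Psi$ is closed. Let $\bA\in C^1(\overline\cQ;\R^2)$ be its primitive with $\bA(0)=0$. We regard $\bx$ and $\Psi$ as functions of $(P,\theta)$ and define the \emph{potential} $H$ of the dipole by
\[
H=\bV\cdot\bn,\qquad \bV=\bA-P\bx+s(P,\Psi)\,\bn .
\]

\begin{lemma}\label{lem:H}
We have $H\in C^2(\cR)$ and $H,H_\theta\in C(\overline\cR)$. In $\cR$,
\begin{gather}
H+H_{\theta\theta}=s(P,\Psi),\qquad H_{PP}=-N(P,H+H_{\theta\theta}),\label{eqH}\\
H_P=s_P(P,\Psi)-\bx\cdot\bn,\qquad H_{P\theta}=-\bx\cdot\bt=x_1\cos\theta+x_2\sin\theta .\label{HP}
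\end{gather}
The boundary values satisfy the following.
\begin{itemize}
\item[(a)] $H(0,\cdot)$ is a multiple of $\sin\theta$, and $H(P_M,\cdot)-S(P_M)$ is a multiple of $\cos\theta$.
\item[(b)] On $\theta=0$: $H=0$ and $H_\theta<0$ for $P<P_C$, while $H_\theta=0$ for $P\ge P_C$. The function $H(\cdot,0)$ is concave.
\item[(c)] On $\theta=\pi$: $H=0$ and $H_\theta>0$ for $P<P_W$, while $H_\theta=0$ for $P\ge P_W$. The function $H(\cdot,\pi)$ is strictly convex on $[P_W,P_T]$ and concave on $[P_T,P_M]$.
\item[(d)] The function $w_H(P)=H(P,0)+H(P,\pi)$ vanishes for $P\le P_W$ and is positive for $P>P_W$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $s_t(P,\Psi)=q$, the terms containing $\dd\Psi$ cancel in $\dd\bV$, and
\[
\dd\bV=(s_P\bn-\bx)\,\dd P+s\,\bt\,\dd\theta .
\]
This gives $H_\theta=\bV\cdot\bt$, the first identity in \eqref{eqH}, and \eqref{HP}. Next, $s_{Pt}\,\dd\Psi=\dd\Psi/q=\bn\cdot\dd\bx$, so $H_{PP}=s_{PP}(P,\Psi)$. This is the second identity in \eqref{eqH}, and it shows that $H_{PP}$ has the sign of $-\Psi$. By continuity these formulas hold on the open sides $\theta=0,\pi$, except at $(P_W,\pi)$.

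By the definition of $\bA$, we have $A_2=0$ on the $x_1$-axis and $A_1=0$ on the $x_2$-axis. By \eqref{decay}, $D\bA=P_W\operatorname{diag}(1,-1)+O(|\bx|^{-2})$. Hence $\bA=P_W(x_1,-x_2)+\bA_\infty+O(|\bx|^{-1})$, and the values on the two axes force $\bA_\infty=0$. Near infinity $s=q\Psi$ and $s_P=\Psi/q$. Therefore
\[
\bV=\bA-P\bx+\Psi\nabla\Psi=O(|\bx|^{-1}),\qquad H_P=(\Psi-\bx\cdot\nabla\Psi)/q=O(|\bx|^{-1}).
\]
So $\bV$ is continuous on $\overline\cR$, and $H$, $H_\theta$, $H_P$ tend to $0$ at $(P_W,\pi)$.

Evaluating $\bV$ at $(a,0)$ and at $\bz$ gives (a). Likewise $H=0$ on the $x_1$-axis and $H_\theta=0$ on the $x_2$-axis. The signs of $H_\theta$ in (b) and (c) follow by integrating $H_{P\theta}=\pm x_1$ from $P_C$ and from $P_W$. The convexity statements follow from the sign of $\Psi$.

For (d), recall that $P_T\le P_C$. On $[P_W,P_T]$ the function $w_H=H(\cdot,\pi)$ is strictly convex, with zero value and slope at $P_W$. On $[P_T,P_M]$ it is concave, with $w_H(P_T)>0$ and $w_H(P_M)=2S(P_M)>0$.
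\end{proof}

\subsection{A Maximum Principle}

For a function $e(P,\theta)$ set $Y[e]=e\cos\theta-e_\theta\sin\theta$. For any constant $c$,
\begin{equation}\label{Y}
\partial_\theta Y[e]=-(e+e_{\theta\theta})\sin\theta,\qquad
\partial_\theta\Big(\frac{e-c\cos\theta}{\sin\theta}\Big)=\frac{c-Y[e]}{\sin^2\theta}.
\end{equation}

\begin{lemma}\label{lem:Y}
Let $e$ be a potential, or the difference of the potentials of two dipoles with the same $f$ and $M$. If $\ell(P)$ is affine, then $Y[e]-\ell$ is constant or does not attain its maximum over $\overline\cR$ in $\cR$.
\end{lemma}

\begin{proof}
By \eqref{N} and \eqref{eqH}, $e_{PP}+b\,(e+e_{\theta\theta})=0$ with $b$ continuous and positive in $\cR$. Thus $Y=Y[e]$ and $X=e_P/\sin\theta$ satisfy $X_P=bY_\theta/\sin^2\theta$ and $X_\theta=-Y_P/\sin^2\theta$. Hence $Y$ is a weak solution of
\[
\partial_P\big(Y_P/\sin^2\theta\big)+\partial_\theta\big(b\,Y_\theta/\sin^2\theta\big)=0 .
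\]
So is $\ell$, and the strong maximum principle \cite[Theorem 8.19]{GT} applies.
\end{proof}

For a continuous function $e$ on $[0,\pi]$ we write
\begin{align*}
e\succeq0\quad&\text{if } e\ge c\cos\theta\text{ for some }c\in\R,\\
e\succ0\quad&\text{if } e\ge c\cos\theta+\delta\sin\theta\text{ for some }c\in\R,\ \delta>0 .
\end{align*}
Necessarily $-e(\pi)\le c\le e(0)$, so the first relation is preserved by uniform limits. The next lemma starts the sliding argument.

\begin{lemma}\label{lem:base}
If $P_W<P<P_M$ and $0<\mu<1$, then $\mu H(P,\cdot)-H(P_W,\cdot)\succ0$.
\end{lemma}

\begin{proof}
\emph{Step 1: $H_P>0$ on $(0,P_C]\times(0,\pi)$.} For $\theta\le\pi/2$ this follows from $H_P(P,0)=0$ and $H_{P\theta}>0$. Fix $\theta>\pi/2$, so that $-\bx\cdot\bn\ge x_1\sin\theta>0$. Wherever $H_P\le0$, \eqref{HP} gives $\Psi<0$ and hence $H_{PP}>0$. So if $H_P\le0$ at one value of $P$, then $H_P<0$ at all smaller values. This means that $\Psi/q\le-x_1\sin\theta$ along a curve tending to $(a,0)$. But at that point $\Psi=o(x_2)$, while $q\gtrsim x_2$ by \eqref{hopf}. This is a contradiction.

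\emph{Step 2.} Let $\ell$ be a tangent line of the concave function $H(\cdot,0)$. By Lemma~\ref{lem:H}(a),(d), we have $Y[H]\le H(P,0)\le\ell$ on $\partial\cR$, with strict inequality on part of the side $\theta=\pi$. Lemma~\ref{lem:Y} gives $Y[H]<\ell$ in $\cR$. As the point of tangency is arbitrary, $Y[H]<H(P,0)$ in $\cR$.

Put $\widehat H=H-H(P,0)\cos\theta$. By \eqref{Y}, $\widehat H/\sin\theta$ is strictly increasing in $\theta$. For $P\ge P_C$ it tends to $0$ as $\theta\to0$, so $\widehat H(P,\cdot)\ge0$. For $P=P_W$ it tends to $0$ as $\theta\to\pi$, so $-H(P_W,\theta)/\sin\theta$ is positive and decreasing.

\emph{Step 3.} For $P>P_W$ we now have $\widehat H(P,\cdot)\ge H(P_W,\cdot)$, by Step 1 if $P\le P_C$ and by Step 2 otherwise. Therefore
\[
e:=\mu\widehat H(P,\cdot)-H(P_W,\cdot)\ge-(1-\mu)H(P_W,\cdot).
\]
So $e/\sin\theta$ has a positive lower bound on $(0,\theta_0]$ for each $\theta_0<\pi$. Since $e(\pi)=\mu w_H(P)>0$, it has one on $(0,\pi)$.
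\end{proof}

\section{Comparison of Potentials}\label{sec:comparison}

In this section $f$ is admissible, and $H$, $K$ are the potentials of two dipoles for $f$ with the same amplitude. The case $H=K$ is allowed. Superscripts, as in $P_W^K$, indicate the dipole. For $0<\lambda\le1$ define, on $[0,\lambda P_M]\times[0,\pi]$,
\[
H^\lambda(P,\theta)=\mu H(P/\lambda,\theta),\qquad \mu=\frac{S(\lambda P_M)}{S(P_M)},\qquad d^\lambda=H^\lambda-K .
\]
Note that $\mu<1$ when $\lambda<1$. Let $q_K$ be $|\nabla\Psi|$ for the second dipole, and set
\[
\cL e=e_{PP}+q_K^{-4}(e+e_{\theta\theta}).
\]
By Lemma~\ref{lem:hodo}, $q_K$ is continuous and positive on $(0,P_M)\times[0,\pi]$. The operator $\cL$ annihilates $\ell(P)\cos\theta$ and $\ell(P)\sin\theta$ for affine $\ell$.

\subsection{Rescaled Potentials}

\begin{lemma}\label{lem:scale}
We have $\cL d^\lambda\le0$ in $(0,\lambda P_M)\times(0,\pi)$. If $\lambda<1$, then
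\begin{equation}\label{tip}
d^\lambda(\lambda P_M,\theta)>d^\lambda(\lambda P_M,0)\cos\theta\qquad\text{for }0<\theta<\pi .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\lambda P_M$, $\eta=\mu/\sqrt\lambda$ and $\widetilde F(t)=\lambda F(t/\eta)$. Define $\tilde s,\widetilde S,\widetilde N$ from $\widetilde F$ as before. Then $\tilde s(P,\eta t)=\mu s(P/\lambda,t)$, so
\[
H^\lambda_{PP}=-\widetilde N(P,H^\lambda+H^\lambda_{\theta\theta}),\qquad \widetilde S(b)=S(b).
\]
We show that, for $P<b$, the function $N$ is defined and satisfies $N\le\widetilde N$ wherever $\widetilde N$ is defined.

Define $g$ on $(0,\infty)$ by $g(F(t))=F(t)/f(t)$. The derivative of $\log g$ with respect to $\log\varphi$ at $\varphi=F(t)$ is $(F/f)'(t)$. It is nondecreasing by admissibility. It is nonnegative because $F/f$ is positive and convex and tends to $0$ as $t\downarrow\gamma$. Hence $g(\varphi/\lambda)/g(\varphi)$ is nondecreasing and at least $1$. The images of Lebesgue measure on $(0,\infty)$ under $F$ and $\widetilde F$ are
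\[
m=\gamma\delta_0+g(\varphi)\frac{\dd\varphi}{\varphi},\qquad
\widetilde m=\eta\gamma\delta_0+\eta\, g(\varphi/\lambda)\frac{\dd\varphi}{\varphi}.
\]
So $\widetilde m=\varrho\,m$ with $\varrho$ nondecreasing on $[0,\infty)$. The equality $\widetilde S(b)=S(b)$ says that
\[
\int_{[0,b]}\sqrt{b-\varphi}\,(\varrho-1)\,\dd m=0 .
\]
The integrand changes sign at most once, from negative to positive. Inserting a bounded nonincreasing factor therefore makes the integral nonpositive. For $0\le\varphi_0<P<b$, the factor $\one_{[0,\varphi_0]}\sqrt{(P-\varphi)/(b-\varphi)}$ gives
\[
\int_{[0,\varphi_0]}\sqrt{2(P-\varphi)}\,\dd\widetilde m\le\int_{[0,\varphi_0]}\sqrt{2(P-\varphi)}\,\dd m .
\]
Let $\sigma=\tilde s(P,\tilde t)\in(0,\widetilde S(P))$ and take $\varphi_0=\widetilde F(\tilde t)$. The left side is at least $\sigma$. So $\sigma=s(P,t)$ for some $t$ with $F(t)\le\widetilde F(\tilde t)$, and $N_\sigma\le\widetilde N_\sigma$ at $(P,\sigma)$ by \eqref{N}. For $\sigma\le0$ both $N$ and $\widetilde N$ equal $\sigma/(4P^2)$. Thus $N\le\widetilde N$.

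By the convexity of $N$ and \eqref{N},
\[
d^\lambda_{PP}\le N(P,K+K_{\theta\theta})-N(P,H^\lambda+H^\lambda_{\theta\theta})\le-q_K^{-4}(d^\lambda+d^\lambda_{\theta\theta}).
\]

Finally let $\lambda<1$. On $P=b$, Lemma~\ref{lem:H} gives $d^\lambda+d^\lambda_{\theta\theta}=S(b)-(K+K_{\theta\theta})>0$ and $d^\lambda_\theta(b,0)=-K_\theta(b,0)\ge0$. Then \eqref{Y} with $c=d^\lambda(b,0)$ yields \eqref{tip}.
\end{proof}

\subsection{The Sliding Argument}

An inequality on two slices extends to the slices between them, provided that $d^\lambda\geq0$ on the middle line $\theta=\pi/2$.

\begin{lemma}\label{lem:interp}
Let $0<\lambda\le1$ and $\min\{P_W^K,P_T^H\}\le P'<P''\le\lambda P_M$, with $P''<P_M$. Let $\ell_1,\ell_2$ be affine. Assume that $\ell_2\ge0$ and $d^\lambda(\cdot,\pi/2)\ge0$ on $[P',P'']$. If
\[
d^\lambda(P,\theta)\ge\ell_1(P)\cos\theta+\ell_2(P)\sin\theta\qquad(0\le\theta\le\pi)
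\]
holds for $P=P'$ and $P=P''$, then it holds for all $P\in[P',P'']$.
\end{lemma}

\begin{proof}
We first show that $e=d^\lambda-\ell_1\cos\theta$ is nonnegative. Let $k(P)=1+P_M^2-P^2$ and
\[
\Theta=Bk(P)\cos\theta-\sin3\theta,\qquad\text{so that}\qquad\cL\Theta=-2B\cos\theta+8q_K^{-4}\sin3\theta .
\]
For large $B$ we have $\Theta>0>\cL\Theta$ on $[P',P'']\times[0,\pi/2]$. Suppose that $e$ is negative somewhere in this rectangle. Let $t>0$ be the least number with $e+t\Theta\ge0$ there. Then $e+t\Theta$ has a zero. The zero is not on the sides $P=P'$, $P=P''$ or $\theta=\pi/2$, where $e\ge0$. It is not interior, since $\cL(e+t\Theta)<0$. So it is a point $(P,0)$ with $P'<P<P''$, and there $d^\lambda_\theta\ge3t>0$.

Since $H^\lambda_\theta\le0$ on $\theta=0$, we get $K_\theta(P,0)<0$. By Lemma~\ref{lem:H}(b), $K(\cdot,0)$ vanishes near $P$. Then $(e+t\Theta)(\cdot,0)=H^\lambda(\cdot,0)-\ell_1+tBk$ is strictly concave near $P$, and cannot have a minimum at $P$. So $e\ge0$ for $\theta\le\pi/2$.

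For $\theta\ge\pi/2$ we use $\Theta(P,\pi-\theta)$. If $e$ is negative somewhere, the zero is now a point $(P,\pi)$ with $d^\lambda_\theta<0$. By Lemma~\ref{lem:H}(c), $K_\theta(P,\pi)>0$. So $P<P_W^K$, and $K(\cdot,\pi)$ vanishes near $P$. The hypothesis on $P'$ then gives $P/\lambda>P_T^H$. Thus $H^\lambda(\cdot,\pi)$ is concave near $P$, and we reach the same contradiction.

Now $e-\ell_2\sin\theta\ge0$ on the whole boundary of $[P',P'']\times[0,\pi]$. For large $B$, the function $\Theta=Bk(P)\sin\theta+\cos2\theta$ satisfies $\Theta>0>\cL\Theta$ on this rectangle. The same touching argument gives $e-\ell_2\sin\theta\ge0$ inside.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $\min\{P_W^K,P_T^H\}\le P_*<P_M$, and assume that $d^\lambda(P_*,\cdot)\succ0$ for all $\lambda\in(P_*/P_M,1)$. Then $d^\lambda(P,\cdot)\succ0$ for all such $\lambda$ and all $P\in[P_*,\lambda P_M)$.
\end{lemma}

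\begin{proof}
Let $J$ be the set of $\lambda\in[P_*/P_M,1)$ such that $d^\lambda(\cdot,\pi/2)>0$ on $[P_*,\lambda P_M]$. It is relatively open, and it contains $P_*/P_M$ by \eqref{tip}.

Let $\lambda\in(P_*/P_M,1)$ lie in the closure of $J$. Then $d^\lambda(\cdot,\pi/2)\ge0$ on $[P_*,\lambda P_M]$. By the hypothesis and \eqref{tip}, Lemma~\ref{lem:interp} applies on this interval with some $\ell_1$ and with $\ell_2(P_*)>0=\ell_2(\lambda P_M)$. It gives $d^\lambda(P,\cdot)\succ0$ for $P_*\le P<\lambda P_M$. Together with \eqref{tip}, this shows that $\lambda\in J$. So $J$ is the whole interval, and the conclusion holds for every $\lambda$.
\end{proof}

\begin{proposition}\label{prop:noorder}
Let $P_*<P_M$ satisfy $P_*\ge P_W^H$ and $P_*\ge\min\{P_W^K,P_T^H\}$. Then there is no $c\in\R$ such that
\[
H(P_*,\theta)-K(P_*,\theta)>c\cos\theta\qquad\text{for all }0<\theta<\pi .
\]
\end{proposition}

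\begin{proof}
We first compare $H$ with itself. By Lemma~\ref{lem:base}, the hypothesis of Lemma~\ref{lem:slide} holds for the pair $(H,H)$ on the slice $P_W^H$. Hence
\begin{equation}\label{self}
(H^\lambda-H)(P,\cdot)\succ0\qquad\text{for }\lambda<1,\quad P_W^H\le P<\lambda P_M .
\end{equation}

Suppose that $c$ exists, and write $d=H-K$. Since $d^\lambda=(H^\lambda-H)+d$, Lemma~\ref{lem:slide} applies to $(H,K)$ on the slice $P_*$. Letting $\lambda\to1$, we find that $d(P,\cdot)\succeq0$ for $P_*\le P<P_M$.

Choose $\max\{P_*,P_C^H,P_C^K\}<P'<P''<P_M$. Lemma~\ref{lem:interp} with $\lambda=1$ and $\ell_2=0$ gives an affine $\ell_1$ with $\ell_1(P_*)=c$ such that $e=d-\ell_1\cos\theta\ge0$ on $[P_*,P'']\times[0,\pi]$. Here $e\not\equiv0$ and $e_{PP}+q_K^{-4}e_{\theta\theta}\le0$, so $e>0$ in the interior. Since $e_\theta=0$ at $(P',0)$ and $(P',\pi)$, Hopf's lemma shows that $e>0$ at these two points as well. Thus $e(P',\cdot)\ge\delta\sin\theta$ for some $\delta>0$.

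For $P'/P_M<\lambda<1$, \eqref{self} now gives $d^\lambda(P',\cdot)\ge c_\lambda\cos\theta+\delta\sin\theta$ with the same $\delta$. We apply Lemma~\ref{lem:interp} on $[P',\lambda P_M]$, using \eqref{tip}, and let $\lambda\to1$. The result is
\begin{equation}\label{linear}
d(P,\pi/2)\ge\delta\,\frac{P_M-P}{P_M-P'}\qquad\text{for }P'\le P<P_M .
\end{equation}

On the other hand, $d(P_M,\pi/2)=0$ by Lemma~\ref{lem:H}(a). On $\theta=\pi/2$, \eqref{HP} gives
\[
d_P=x_1^H-x_1^K+\int_{\Psi^K}^{\Psi^H}\frac{\dd\tau}{\sqrt{2(P-F(\tau))}} .
\]
As $P\to P_M$, both $x_1$ and $q$ tend to $0$, and $\Psi\to M>\gamma$, for each dipole. Since $f\ge f_0>0$ near $M$, the integral is at most $|q_H-q_K|/f_0$ in absolute value. So $d_P\to0$ and $d(P,\pi/2)=o(P_M-P)$. This contradicts \eqref{linear}.
\end{proof}

\section{Variational Principle for Admissible Vorticity Functions}\label{sec:ground}

Let $f$ be as in Theorem~\ref{thm:stable}, and fix $W>0$. We construct a dipole by a min--max over dilations, as is done for scalar field equations in \cite{JT}. Compactness follows the scheme of Lions \cite{Li}, as in \cite[Section 5]{ACJSW}.

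We use the following estimates from \cite[Section 2]{ACJSW}. For $1<p\le\infty$, put $[\omega]_p=\|x_2\omega\|_1^{\alpha}\|\omega\|_p^{1-\alpha}$ with $\alpha=\frac{2p-2}{3p-2}$. When these quantities are finite,
\begin{equation}\label{est}
\|\cG[\omega]\|_\infty\lesssim_p[\omega]_p,\qquad
\int|\xi|\,\cG[|\omega|]\lesssim_p[\xi]_p[\omega]_p,\qquad 2E(\omega)=\|\nabla\cG[\omega]\|_2^2 .
\end{equation}

\subsection{A Sharp Energy Inequality}

For $\omega\ge0$ define the Casimir
\[
C(\omega)=\int_{\R^2_+}F^*(\omega)\,\dd\bx,\qquad F^*(z)=\sup_{t\in\R}(tz-F(t)).
\]
Let $\mathcal X$ be the set of $\omega\ge0$ with $I(\omega)+C(\omega)<\infty$. The function $F/f$ is convex and vanishes at $\gamma$, so $tf/F$ is nonincreasing on $(\gamma,\infty)$. Thus $\log F$ is concave in $\log t$, and a tangent line gives $F(t)\lesssim t_+^{p'}$ for some $p'\geq1$. We have $p'>1$ unless $f=f_\infty$. With $p$ the conjugate exponent, it follows that on $\mathcal X$
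\begin{equation}\label{Lp}
\|\omega\|_p\lesssim C(\omega)^{1/p}\qquad(\text{read }\|\omega\|_\infty\le1\text{ if }f=f_\infty).
\end{equation}

The dilation $\omega(\cdot/\rho)$ multiplies $I$, $C$, $E$ by $\rho^3$, $\rho^2$, $\rho^4$. Set
\[
J_*=\inf_{0\ne\omega\in\mathcal X}J(\omega),\qquad J(\omega)=\max_{\rho>0}\big(\rho^3WI(\omega)+\rho^2C(\omega)-\rho^4E(\omega)\big).
\]
After a dilation the maximum is attained at $\rho=1$, which means that
\begin{equation}\label{normal}
4E=3WI+2C,\qquad J=\tfrac14WI+\tfrac12C .
\end{equation}
Then \eqref{est} and \eqref{Lp} give $J\le E\lesssim J^{(4p-2)/(3p-2)}$. The exponent exceeds $1$, so $J_*>0$. With $t=1/\rho$, the inequality $J\ge J_*$ becomes
\begin{equation}\label{sharp}
E(\omega)\le\cE(I(\omega),C(\omega)),\qquad \cE(I,C):=\max_{t\ge0}\big(WIt+Ct^2-J_*t^4\big).
\end{equation}

For $I,C\ge0$ not both zero, the maximum is attained at a unique $t=t(I,C)>0$. So $\cE$ is differentiable there, with gradient $(Wt,t^2)$. For two such pairs, evaluating at the larger of their two maximum points gives
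\begin{equation}\label{super}
\cE(I_1,C_1)+\cE(I_2,C_2)<\cE(I_1+I_2,C_1+C_2).
\end{equation}
We call a triple $(I,C,E)$ \emph{optimal} if $E=\cE(I,C)>0$ and $t(I,C)=1$. A \emph{ground state} is an element of $\mathcal X$ whose triple is optimal.

\begin{lemma}\label{lem:EL}
Every ground state $\omega$ is a dipole for $f$ with speed $W$.
\end{lemma}

\begin{proof}
Let $\Psi=\cG[\omega]-Wx_2$ and $\xi\in\mathcal X$. Apply \eqref{sharp} to $\omega+\varepsilon(\xi-\omega)$, use the convexity of $C$, and let $\varepsilon\downarrow0$. This gives $\int\Psi(\xi-\omega)\le C(\xi)-C(\omega)$. Taking $\xi=f(\Psi)$ in $B_R$ and $\xi=\omega$ elsewhere, we obtain
\[
\int_{B_R\cap\R^2_+}\big(F^*(\omega)+F(\Psi)-\Psi\omega\big)\le0 .
\]
The integrand is nonnegative, so it vanishes, and $\omega\in\partial F(\Psi)$ a.e. Hence $\omega$ is bounded, and $\omega=f(\Psi)$ where $\Psi\ne\gamma$. On $\{\Psi=\gamma\}$ we have $\omega=-\Delta\Psi=0=f(\gamma)$ a.e.

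For the support we argue as in \cite[Section 4]{ACJSW}. Since $\omega$ and $\cG[\omega]$ are bounded, $\cG[\omega]/x_2$ is uniformly continuous. It lies in $L^2$ by Hardy's inequality, so it tends to $0$ at infinity. Thus $\{\Psi>0\}$ is bounded.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:compact}
Let $\omega_n\in\mathcal X$, and suppose that $(I,C,E)(\omega_n)$ tends to an optimal triple $(\bar I,\bar C,\bar E)$. After horizontal translations, a subsequence converges a.e.\ to a ground state with this triple. In particular, a ground state exists.
\end{proposition}

\begin{proof}
Let $\psi_n=\cG[\omega_n]$. By \eqref{est} and \eqref{Lp}, the norms $\|\omega_n\|_p$, $\|\psi_n\|_\infty$ and $\|\nabla\psi_n\|_2$ are bounded. By elliptic regularity the $\psi_n$ are equicontinuous on $\overline{\R^2_+}$. For $\varepsilon>0$,
\[
2E(\omega_n)\le\varepsilon I(\omega_n)+\|\omega_n\|_p\,|\{\psi_n>\varepsilon x_2\}|^{1/p'}\sup(\psi_n-\varepsilon x_2)_+ .
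\]
The measure on the right is bounded in $n$ by Hardy's inequality. So for a small fixed $\varepsilon$ there are points at which $\psi_n-\varepsilon x_2$ is bounded away from zero. Their heights are bounded, and we translate them to the $x_2$-axis.

Along a subsequence, $\omega_n\rightharpoonup\omega$ in $L^p$ (weakly-$*$ if $p=\infty$), and $\omega\in\mathcal X$ by lower semicontinuity. We have $G(\bx,\cdot)\in L^{p'}_{\rm loc}$ and $G(\bx,\by)=o(y_2)$ as $|\by|\to\infty$. Hence $\psi_n\to\psi=\cG[\omega]$ pointwise, and so locally uniformly. In particular $\omega\ne0$.

For fixed $R$ we have $E(\omega_n\one_{B_R})\to E(\omega\one_{B_R})$, because $G$ is locally in $L^{p'}$. Therefore
\[
E(\omega_n\one_{B_R^c})\to\bar E-\int_{B_R}\psi\,\omega+E(\omega\one_{B_R}).
\]
Apply \eqref{sharp} to $\omega_n\one_{B_R^c}$, use the weak lower semicontinuity of $I$ and $C$ on $B_R$, and let $R\to\infty$. This gives $\bar E-E(\omega)\le\cE(\bar I-I(\omega),\bar C-C(\omega))$. By \eqref{sharp} and \eqref{super}, this is possible only if $(I,C,E)(\omega)=(\bar I,\bar C,\bar E)$. So $\omega$ is a ground state.

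Let $\Psi=\psi-Wx_2$. By Lemma~\ref{lem:EL}, $\omega$ has bounded support, so $\int\psi\,\omega_n=\int\psi_n\omega\to\int\psi\,\omega$. Hence
\[
\int\big(F^*(\omega_n)+F(\Psi)-\Psi\omega_n\big)\to\int\big(F^*(\omega)+F(\Psi)-\Psi\omega\big)=0 .
\]
Where $\Psi\ne\gamma$, the integrand is a nonnegative, lower semicontinuous, convex function of $\omega_n$ that vanishes only at $f(\Psi)$. So a subsequence converges to $\omega$ a.e.\ on this set. On $\{\Psi=\gamma\}$ the nonnegative functions $\omega_n$ tend weakly to $0$, hence to $0$ in $L^1_{\rm loc}$. This proves the convergence.

Finally, take a minimizing sequence for $J$ normalized by \eqref{normal}. Its triples are bounded, and every limit of them is optimal. So a ground state exists.
\end{proof}

\section{Uniqueness and Stability of Sadovskii Vortices}\label{sec:proofs}

We now prove the three theorems, beginning with the general uniqueness statement.

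\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Center the two dipoles, let $H$ and $K$ be their potentials, and put $d=H-K$. By Lemma~\ref{lem:H}(a), $Y[d]$ vanishes for $P=0$ and equals a constant $c_0$ for $P=P_M$. So
\[
Z=Y[d]-c_0P/P_M
\]
vanishes on these two sides. We claim that $Z\equiv0$. If not, we may assume that $\max Z>0$, after exchanging $H$ and $K$ if necessary. By Lemma~\ref{lem:Y}, the maximum is attained only at points with $\theta\in\{0,\pi\}$ and $0<P<P_M$.

\medskip
\noindent\emph{Case 1: the maximum is attained at a point $(P_*,0)$.}
On $[0,P_C^H]$ the function $Z(P,0)=-K(P,0)-c_0P/P_M$ is convex and vanishes at $0$. So it cannot have a positive interior maximum, and $P_*\ge P_C^H\ge P_T^H>P_W^H$. In particular $d_\theta(P_*,0)=-K_\theta(P_*,0)\ge0$.

Let $c=d(P_*,0)$. Then $Y[d](P_*,\cdot)<c$ on $(0,\pi)$. By \eqref{Y}, the quotient $(d-c\cos\theta)/\sin\theta$ increases strictly along this slice, starting from $d_\theta(P_*,0)\geq0$. So $d(P_*,\theta)>c\cos\theta$ on $(0,\pi)$. This contradicts Proposition~\ref{prop:noorder}.

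\medskip
\noindent\emph{Case 2: the maximum is attained at a point $(P_*,\pi)$, and not on $\theta=0$.}
Then $-d(P_*,\pi)>d(P_*,0)$, that is, $w_K(P_*)>w_H(P_*)\ge0$. By Lemma~\ref{lem:H}(d), $P_*>P_W^K$. In particular $d_\theta(P_*,\pi)=H_\theta(P_*,\pi)\ge0$.

If $P_*<P_W^H$, then $Z(P,\pi)=K(P,\pi)-c_0P/P_M$ near $P_*$. This function is strictly convex on $[P_W^K,P_T^K]$, so $P_*\ge P_T^K$. Thus $P_*\ge\min\{P_W^H,P_T^K\}$ in any case.

Let $c=-d(P_*,\pi)$. Again $(d-c\cos\theta)/\sin\theta$ increases strictly along the slice, and now it tends to $-d_\theta(P_*,\pi)\le0$ as $\theta\to\pi$. So $(K-H)(P_*,\theta)>-c\cos\theta$ on $(0,\pi)$. This contradicts Proposition~\ref{prop:noorder} for the pair $(K,H)$.

\medskip
Hence $Z\equiv0$, and $d+d_{\theta\theta}=0$ by \eqref{Y}. By \eqref{eqH}, the two dipoles have the same function $\Psi(P,\theta)$, and $d_{PP}=0$. So $d=\ell_1(P)\cos\theta+\ell_2(P)\sin\theta$ with $\ell_1,\ell_2$ affine. Since $d(P,0)=0$ near $P=0$ and $d_\theta(P,0)=0$ near $P=P_M$, we get $d=0$. By \eqref{HP} the maps $\bx(P,\theta)$ also agree. Thus the two stream functions $\Psi$ agree in $\cQ$, and by symmetry in $\R^2_+$.
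\end{proof}

For $f=f_p$, put $m=1/(p-1)$, with $m=0$ if $p=\infty$. If a dipole has stream function $\Psi$, amplitude $M$ and speed $W$, then
\begin{equation}\label{scaling}
M^{-1}\Psi\big(M^{(1-m)/2}\bx\big)
\end{equation}
is the stream function of a dipole for $f_p$ with amplitude $1$ and speed $WM^{-(1+m)/2}$. By Theorem~\ref{thm:unique}, all dipoles for $f_p$ therefore agree up to translation and scaling. In particular, two of them with the same speed are translates.

\subsection{Stability}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\bar\omega$ be a ground state. It is a dipole with speed $W$ by Lemma~\ref{lem:EL}. By Lemma~\ref{lem:top}, $\Psi>0$ in a half-disc about the origin, so $\bar\omega$ is a Sadovskii vortex if $\gamma=0$. For the function \eqref{flat}, Schauder estimates give $\Psi\in C^\infty(\overline{\R^2_+})$. All derivatives of $f(\Psi)$ vanish on $\{x_2=0\}$, because all derivatives of $f$ vanish at $0$. So the odd extension is smooth.

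Suppose that $\bar\omega$ is not stable for some $r$ and one of the two norms. Then there are data $\zeta_{0,n}\to\bar\omega$ and times $t_n$ such that the solutions $\zeta_n$ at time $t_n$ stay a fixed distance from all translates of $\bar\omega$.

The Casimir of $\zeta_n$ need not be controlled. We therefore transport a comparison function along the perturbed flow, a device also used in \cite{BNL}. Let $\xi_n$ be the result of transporting $\min\{\zeta_{0,n},\bar\omega\}$ by the flow of the $n$th solution up to time $t_n$. Then
\begin{equation}\label{trunc}
0\le\xi_n\le\zeta_n,\qquad \|\xi_n\|_j\le\|\bar\omega\|_j,\qquad \|\zeta_n-\xi_n\|_j\le\|\zeta_{0,n}-\bar\omega\|_j\qquad(1\le j\le\infty).
\end{equation}
Also $C(\xi_n)\le C(\bar\omega)$ and $I(\xi_n)\le I(\zeta_n)\to I(\bar\omega)$. Energy conservation and \eqref{est} with exponent $r$ give $E(\xi_n)\to E(\bar\omega)$. Since $\cE$ is strictly increasing in each variable, \eqref{sharp} forces $I(\xi_n)\to I(\bar\omega)$ and $C(\xi_n)\to C(\bar\omega)$. By Proposition~\ref{prop:compact}, after translations and along a subsequence, $\xi_n$ converges a.e.\ to a ground state $\omega$.

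We claim that $\omega$ is a translate of $\bar\omega$. For $f=f_\infty$ this holds because both have speed $W$. Let $f$ be strictly increasing on $(\gamma,\infty)$. By \eqref{trunc}, $\|\omega\|_\infty\le\|\bar\omega\|_\infty$. Suppose that $\|\omega\|_\infty<z<\|\bar\omega\|_\infty$. Then $\liminf|\{\xi_n>z\}|\ge|\{\bar\omega>z\}|>0$, and on these sets
\[
F^*(\xi_n)-F^*(\omega)\ge F^*(z)-F^*(\|\omega\|_\infty)>0 .
\]
But $F^*(\xi_n)\to F^*(\omega)$ a.e., and the integrals converge, so the convergence holds in $L^1$. This is a contradiction. Thus $\|\omega\|_\infty=\|\bar\omega\|_\infty$. Since $f$ is strictly increasing, the two dipoles have the same amplitude, and Theorem~\ref{thm:unique} proves the claim.

After a further translation, $\xi_n\to\bar\omega$ a.e. The norm bounds in \eqref{trunc} and $I(\xi_n)\to I(\bar\omega)$ then give convergence in $L^1$, in $L^r$ and in the impulse norm. Finally, $\|x_2(\zeta_n-\xi_n)\|_1=I(\zeta_n)-I(\xi_n)\to0$. Together with \eqref{trunc}, this shows that the translated $\zeta_n$ converge to $\bar\omega$ in the chosen norm, contrary to the choice of $t_n$.
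\end{proof}

\subsection{The Sadovskii Family}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Fix $\omega_p\in\cS(p)$; it exists and solves \eqref{EL} by \cite{ACJSW}. Replacing $\Psi$ by $\Psi(\bx/\sqrt\kappa)$ turns a solution of \eqref{EL} into a dipole for $f_p$. So (i) follows from Theorem~\ref{thm:unique} and \eqref{scaling}.

By (i), every maximizer has the form $\varepsilon\omega_p(\rho(\bx-c\be_1))$. It saturates both constraints, so $\varepsilon\rho^{-3}=\varepsilon\rho^{-2/p}=1$. Hence $\varepsilon=\rho=1$, which proves (ii).

By (i), the stable dipole that Theorem~\ref{thm:stable} provides for $f_p$ is a rescaled translate of $\omega_p$. Orbital stability is invariant under the scalings of \eqref{euler}, and (iii) follows.
\end{proof}

\end{document}
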